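\documentclass[9pt]{amsart}
\usepackage{amsthm, amsfonts, amssymb, amsmath}
\usepackage[margin=3.5cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\D}{\mathsf{C}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title{Affine designs and finite valuation rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{05B05, 05B15, 11T24}

\begin{abstract}
We construct affine designs with three blocks in each parallel class and $3^tm^2$ points, for every odd $m$ and all sufficiently large $t$. This disproves Shrikhande's conjecture that every affine design has the parameters of an affine space or of a Hadamard $3$-design. The main tool is a theorem that prescribes the Fourier coefficients of a function on $\F_3^{k}$. We prove it by means of the trace form and the multiplicative characters of a finite valuation ring.
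\end{abstract}
\maketitle

\section{Introduction}
\subsection{Affine designs} A $2$-design is \emph{affine} if its blocks fall into parallel classes, each a partition of the point set, so that any two blocks from different classes share the same number $\mu$ of points. If a class has $s$ blocks, we speak of an $\AD(s,\mu)$. Such a design has $v=s^2\mu$ points and $(v-1)/(s-1)$ classes \cite{Bose}.

Two families are classical. The hyperplanes of an affine space give examples in which $s$ is a prime power and $\mu$ is a power of $s$. Hadamard matrices give the examples with $s=2$. Many designs share these parameters \cite{Jun} but, to the best of our knowledge, none with other parameters has been found. The conjecture that there are none is usually attributed to Shrikhande \cite{Shr}; see \cite{BJL, IS} for background. For $s=3$, it predicts that $\mu$ is a power of $3$. We show that this is false, and we determine which prime-to-$3$ parts of $\mu$ occur.

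\begin{thm}\label{thm: main}
Let $h$ be a positive integer not divisible by $3$. If $h$ is an odd square, then an $\AD(3,3^th)$ exists for all sufficiently large $t$. Otherwise, it exists for no $t$.
\end{thm}

The second assertion is the classical determinant condition, and our contribution is the first. Its counterpart for $s=2$ is Seberry's theorem that Hadamard matrices of order $2^th$ exist for all large $t$ \cite{Seb}. Reading parallel classes as columns gives the following.

\begin{cor}
Let $m$ be odd, and let $v=3^tm^2$ with $t$ sufficiently large. Then there is an orthogonal array of strength $2$ with three levels, $v$ runs, and $(v-1)/2$ factors. Its runs form an equidistant ternary code of distance $v/3$.
\end{cor}

These arrays attain Rao's bound \cite{HSS}. The closest earlier three-level constructions that we know, with $v$ not a power of $3$, are those of Bose--Bush \cite{BB} and Addelman--Kempthorne \cite{AK}. They have $v=2\cdot 3^t$ runs and $v/2-2$ factors.

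We treat only $s=3$, and we make no attempt to estimate the threshold for $t$, which is very large. In particular, we do not decide whether an $\AD(3,25)$ exists.

\subsection{Prescribed Fourier coefficients} Let $\omega=e^{2\pi i/3}$, $\Omega=\{1,\omega,\omega^2\}$, and $R=\Z[\omega,1/3]$. Elements of $\Z[1/3]$ are called \emph{triadic}. We expand a vector-valued function on a finite $\F_3$-space $V$ as $F=\sum_{\xi\in \hat V}\hat F(\xi)\chi_\xi$, where the $\chi_\xi$ are the characters of $V$.

By Parseval's identity, the values and the coefficients of $F$ have the same second moments, up to normalization. By Fourier inversion, they span the same $R$-module. Our main technical result is a converse.

\begin{thm}\label{thm: fourier}
Let $\A$ and $\B$ be finitely supported probability distributions on $\Q(\omega)^D$, with triadic probabilities and $0\notin\supp\B$. Assume that their supports span the same $R$-module, and that the mean of $xx^*$ is the same under $\A$ and $\B$. Then, for some $k$, there is a function $F:\F_3^{2k}\to \Omega\cdot\supp\A$ such that $3^k\hat F(\xi)\in\Omega\cdot\supp\B$ for every $\xi$.
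\end{thm}

Two lemmas in the proof echo an idea of Nica \cite{Nica}. He replaces a dot product by the trace form of an extension of finite valuation rings, and then lets the characters of the unit group carry out the spectral analysis. We use similar tools constructively. We identify $V$ with a field $K$ and pass to the ring $K[\pi]/(\pi^{|K|})$. There, \emph{every} function of $a\in K$ can be read off the unit $1+a\pi$, either by multiplicative characters or by the trace form. This allows us to rearrange and recombine Fourier coefficients freely.

Several ideas are borrowed. Lemma~\ref{lem: sort} inserts a perfect randomized encoding, in the sense of Applebaum, Ishai and Kushilevitz \cite{AIK}, into the Maiorana--McFarland construction \cite{McF}. Lemma~\ref{lem: shear} is similar in spirit to gate teleportation \cite{GC}. Lemma~\ref{lem: monoid} combines an argument of Jordan--von Neumann type \cite{JvN} with the removal of a catalyst, as in \cite{Fri}.

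\subsection{From Fourier coefficients to designs} An $\AD(3,\mu)$ amounts to a Butson Hadamard matrix over $\Omega$ whose columns are the constant vector and a set of conjugate pairs. For recent constructions of Butson matrices, see \cite{OS}. The pairing is the difficulty: conjugation links the coefficients at $\xi$ and $-\xi$, and Theorem~\ref{thm: fourier} does not control such links. We get around this by confining all columns to a fixed subspace that is orthogonal to its own conjugate.

We first solve the problem with entries in $R$ (Section~\ref{sec: half}). We then enlarge the resulting subspace until it has a tight frame with entries in $\Omega\cup\{0\}$ (Sections~\ref{sec: seeds} and \ref{sec: frame}), and we apply Theorem~\ref{thm: fourier} (Section~\ref{sec: design}). The proof of Theorem~\ref{thm: fourier} is deferred to Sections~\ref{sec: ring} and \ref{sec: proof}.

Throughout, powers of $3$ may have negative exponents. Since $\sqrt{-3}=1+2\omega$ is a unit of $R$, rescaling by a unit can multiply a squared length by any power of $3$. We write $V^+$ for a set containing one element from each pair $\pm\xi\neq 0$ in $V$.

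\section{Half-bases}\label{sec: half}
Let $X$ be a finite set. A vector in $\C^X$ is \emph{full} if its entries are in $\Omega$, and \emph{partial} if they are in $\Omega\cup\{0\}$.

\begin{defn}
A \emph{half-basis} on $X$ is a family $(\beta_i)$ in $R^X$ such that the all-ones vector $\one$, the $\beta_i$, and the $\bar\beta_i$ form an orthogonal basis of $\C^X$.
\end{defn}

\begin{lem}\label{lem: dictionary}
A half-basis of full vectors on $v\geq 9$ points yields an $\AD(3,v/9)$. It also yields a half-basis of full vectors on $3v$ points.
\end{lem}
\begin{proof}
Let $f_1,\dots,f_r$ be the half-basis, and take the fibers of the $f_i$ as blocks. By orthogonality, each $f_i$ is equidistributed on $\Omega$, and each pair $(f_i,f_j)$ with $i\neq j$ is equidistributed on $\Omega^2$. The square matrix with columns $\one,f_i,\bar f_i$ has orthogonal rows as well. So if two points lie in $\lambda$ common blocks, then $1+2\lambda-(r-\lambda)=0$. Thus $\lambda$ is constant, and we have an affine design.

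On $X\times \F_3$, take the vectors $f_i\otimes\one$ and $g\otimes\chi$. Here $\chi$ is a fixed non-trivial character, and $g$ runs over $\one,f_i,\bar f_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}, non-existence]
An $\AD(3,\mu)$ with $r$ classes has $v=2r+1$ points, so $\mu$ is odd. To each class $\{B_1,B_2,B_3\}$, attach the vectors $\one_{B_1}-\one_{B_2}$ and $\one_{B_1}+\one_{B_2}-2\cdot\one_{B_3}$. Together with $\one$, they form an orthogonal basis of integer vectors, with Gram determinant $v\,(4v^2/3)^r$. Hence $3^rv$ is a square.
\end{proof}

From now on we fix $m>1$ coprime to $6$. By Lemma~\ref{lem: dictionary}, it remains to find one half-basis of full vectors on $m^2$ times a power of $3$ points.

\begin{lem}\label{lem: rational}
On a set of $m^2$ points, there is a half-basis in which each squared length is $m^2$ times a power of $3$.
\end{lem}
\begin{proof}
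Let $3^k<m<3^{k+1}$, and put $n_1=(9^{k+1}-m^2)/8$ and $n_2=9(m^2-9^k)/8$. These are positive integers with sum $m^2$, and $9$ divides $n_2$. A vector $u$ with $n_1$ entries $\pm3^{-k}$ and $n_2$ entries $\pm 3^{-k-1}$ has length $1$.

Pick $c$ of the form $2\cdot 3^j$ or $4\cdot 3^j$, $j\geq 0$, in the interval $[2m/3,4m/3]$. As the signs vary, $3^{k+1}\,\one\cdot u$ takes every odd value of modulus at most $3n_1+n_2$. Since $3^{k+1}|c-m|<m^2$, we can arrange that $\one\cdot u=c-m$.

Let $w=\one+mu$. Then $\|w\|^2=2mc$, and the entries of $w$ lie in $2\Z[1/3]$. So $M=mI-ww^T/c$ has triadic entries. Moreover, $M$ is $m$ times a reflection, and $Mu=-\one$.

It now suffices to find an orthogonal basis of $u^\perp$ consisting of conjugate pairs of vectors over $R$, with squared lengths that are powers of $3$; we then apply $M$. Collect the small entries of $u$ in groups of nine, and leave the large ones as singletons. This gives $9^k$ groups, each carrying squared length $9^{-k}$. Take the restriction of $u$ to a group of nine, times a non-trivial character of $\F_3^2$. Also take $u$ times a non-trivial character of $\F_3^{2k}$, viewed as a function of the group. These are $m^2-1$ vectors of the required kind.
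\end{proof}

\section{Seeds}\label{sec: seeds}
Next, we realize the vectors of Lemma~\ref{lem: rational} as averages of partial vectors, in a way that respects conjugation.

\begin{defn}
A \emph{splitting} of $R^Z$ is a pair of submodules $(L,L')$ such that $L$ and $\overline{L'}$ are spanned by complementary parts of an orthonormal basis of $R^Z$. The pair $(R^Z,0)$ is the \emph{trivial} splitting.

A \emph{seed} for $b\in R^Z$ is a function $f:Y\to(\Omega\cup\{0\})^Z$ on an $\F_3$-space $Y$ with the following two properties. The mean $\hat f(0)$ is $b$ times a power of $3$. For each $\xi\neq 0$, there is a splitting $(L,L')$ with $\hat f(\xi)\in L$ and $\hat f(-\xi)\in L'$.
\end{defn}

\begin{lem}\label{lem: seed}
Let $b\in R^{Z_0}$ satisfy $\sum b_z=\sum b_z^2=0$. If $Z\supseteq Z_0$ is large enough, then $b$, extended by zero, has a seed.
\end{lem}
\begin{proof}
We may assume that $b$ has entries in $\Z[\omega]$. Every element of $\Z[\omega]$ is a sum of elements of $\Omega$. So there are functions $g_z:Y_0\to\Omega\cup\{0\}$, on a non-zero $\F_3$-space, with $\sum_y g_z(y)=b_z$. View them as functions on $Y=Y_0\times\F_3$. We will adjoin further coordinate functions, all of mean zero.

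\emph{Step 1: orthogonality.} For a function $g$ on $Y$, put $r_g(t)=\sum_y g(y)g(y+t)$. Its coefficient at $\xi$ is $|Y|\,\hat g(\xi)\hat g(-\xi)$. The function $r=\sum_z r_{g_z}$ is even, and its values lie in $3\Z[\omega]$. As $g_z^2=\bar g_z$, we have
\begin{align*}
r(0)=3\sum \bar b_z=0,\qquad \sum_t r(t)=9\sum b_z^2=0.
\end{align*}
Write $\Delta_t=\delta_t+\delta_{-t}$. It follows that $-r$ is a $\Z[\omega]$-combination of functions $3(\Delta_t-\Delta_{t'})$, with $t\neq t'$ in $Y^+$. The mean-zero function $g=\delta_0+\omega\delta_t+\omega^2\delta_{t'}$ has
\begin{align*}
r_g=\omega\Delta_t+\omega^2\Delta_{t'}+\Delta_{t-t'}.
\end{align*}
Exchanging $t$ and $t'$ and subtracting gives $\sqrt{-3}\,(\Delta_t-\Delta_{t'})$. Also, $r_{\omega g}=\omega^2r_g$. Hence $-r$ is a sum of functions $r_g$, each $g$ being a partial vector of mean zero. Adjoin these $g$ as new coordinates. The resulting function $f$ satisfies
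\begin{align}\label{eq: perp}
\hat f(\xi)\perp\overline{\hat f(-\xi)}\qquad\textrm{for all }\xi .
\end{align}

\emph{Step 2: lengths.} For each $\xi\in\hat Y^+$, choose $k_\xi\geq 1$ so that the integer $|Y|^2\|\hat f(\xi)\|^2+k_\xi$ is a power of $3$. View $f$ as a function of $(y,y')\in Y\times Y$ that ignores $y'$. For each $\xi\in \hat Y^+$, adjoin $k_\xi$ coordinates equal to $\chi_\xi(y)\delta_0(y')$. Each of them has coefficient $1/|Y|$ at the frequencies $(\xi,\xi')$, and $0$ elsewhere. Finally, extend $f$ by zero to all of $Z$, keeping at least one zero coordinate $z_0$.

If $\xi'\neq 0$, then $\hat f$ vanishes at one of $\pm(\xi,\xi')$, so the trivial splitting or its reverse will do. At the frequencies $\pm(\xi,0)$, with $\xi\in\hat Y^+$, relation \eqref{eq: perp} still holds. Moreover, $\hat f(\xi,0)$ is now a unit multiple of a vector $e\in R^Z$ of length $1$, with $e_{z_0}=0$. The reflection $I-(e-\delta_{z_0})(e-\delta_{z_0})^*$ has entries in $R$, and it maps $\delta_{z_0}$ to $e$. So $e$ belongs to an orthonormal basis of $R^Z$, and we use the splitting $(Re,\overline{e^\perp})$.
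\end{proof}

\section{A tight frame of partial vectors}\label{sec: frame}
Call a half-basis \emph{admissible} if each squared length is a power of $3$, or $m^2$ times a power of $3$.

\begin{prop}\label{prop: frame}
There is a set $X$, whose size $n$ is $m^2$ times a power of $3$, and an admissible half-basis on $X$, with the following property. Let $\Lambda$ be its $R$-span, and let $P$ be the orthogonal projection onto its complex span. Then there are finitely many partial vectors $f$ that span $\Lambda$ over $R$, and positive triadic weights $w_f$, such that
\begin{align*}
\sum w_f\, ff^*=nP.
\end{align*}
\end{prop}
\begin{proof}
Let $(b_i)$ be the half-basis of Lemma~\ref{lem: rational}, on a set $Z_0$. Put $Z=Z_0\times T_0$, where $T_0$ is a large $\F_3$-space. The vectors $b_i\otimes\delta_t$ for $t\in T_0$, and $\one\otimes\chi_\tau$ for $\tau\in\hat T_0^+$, form a half-basis on $Z$. Let $L_0$ be its $R$-span. Each member has a seed: use Lemma~\ref{lem: seed} for the first kind, and a constant function for the second.

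We will take $X=Z\times V$ for an $\F_3$-space $V$, and we will assign a splitting $(L_\xi,L_{-\xi})$ to each pair $\pm\xi\neq 0$ in $\hat V$. Then $\Lambda=\bigoplus_\xi L_\xi\otimes\chi_\xi$ is spanned by an admissible half-basis. Let $P_\xi$ be the projection onto the complex span of $L_\xi$. We seek weighted functions $f:V\to(\Omega\cup\{0\})^Z$ such that, for each $\xi$,
\begin{align}\label{eq: fiber}
\textrm{the }\hat f(\xi)\textrm{ span }L_\xi\textrm{ over }R,\qquad \sum w_f\,\hat f(\xi)\hat f(\xi)^*=|Z|\,P_\xi .
\end{align}
This suffices. Indeed, the translates of $f$ span the same $R$-module as the vectors $\hat f(\xi)\otimes\chi_\xi$, and the average of $ff^*$ over these translates is $\sum_\xi \hat f(\xi)\hat f(\xi)^*\otimes\chi_\xi\chi_\xi^*$.

\emph{Step 1: frequency zero.} Give each seed $f$ the weight $|Z|/\|\hat f(0)\|^2$, which is a power of $3$. Then \eqref{eq: fiber} holds at $0$. Now \emph{dilute}: replace each seed by $3^e$ copies, in independent variables, which share its weight equally. Let $V_1$ be the product of the domains of all the copies. A pair $\pm \xi\neq 0$ that comes from a single factor receives the splitting supplied by that seed. All other pairs receive the trivial splitting.

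\emph{Step 2: the other frequencies of $V_1$.} At $\xi\neq 0$, the sum in \eqref{eq: fiber} is so far of the form $w\,uu^*$, with $u\in L_\xi$. The vector $u$ comes from a finite list that does not depend on $e$, while $w$ is as small as we wish. Work in the orthonormal basis of $L_\xi$. Multiply the coordinates of $u$ by elements of $\Omega$ in all the other ways, and give each resulting vector weight $w$. The total becomes diagonal, with triadic entries that are less than $|Z|$ when $e$ is large. Therefore
\begin{align*}
|Z|\,P_\xi-w\,uu^*=\sum w'\,u'u'^*,
\end{align*}
with positive triadic $w'$, and with vectors $u'\in L_\xi$ that include the basis.

For each term $(\xi,w',u')$, choose functions $g_z$, $z\in Z$, with values in $\Omega\cup\{0\}$ and means $\epsilon u'_z$. Here $\epsilon$ is a small power of $3$, and each $g_z$ depends on its own new variable $x_z$. Take the function with coordinates $\chi_\xi(y)g_z(x_z)$, where $y\in V_1$. Give it weight $w'/\epsilon^2$, and dilute it in the new variables. Let $V_2$ be the product of the domains of all the new variables, and let $V=V_1\times V_2$. Keep the old splittings at the frequencies $(\xi,0)$. Now \eqref{eq: fiber} holds at all of them.

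\emph{Step 3: the remaining frequencies.} Consider $(\xi,\eta)$ with $\eta\neq 0$. A non-zero coefficient occurs there only if $\eta$ comes from a single variable $x_z$ attached to $\xi$. That coefficient belongs to a single function, and it is a multiple of $\delta_z$. As each variable is attached to just one $\xi\neq 0$, no function has a non-zero coefficient at $(-\xi,-\eta)$. So we may use trivial splittings at all these frequencies, with $L_{(\xi,\eta)}=R^Z$ wherever a non-zero coefficient occurs. After enough dilution, the sum in \eqref{eq: fiber} is diagonal, with triadic entries less than $|Z|$. Wherever $L_{(\xi,\eta)}=R^Z$, we complete it by using the partial vectors $\delta_z\otimes\chi_{(\xi,\eta)}$.
\end{proof}

\section{Construction of the designs}\label{sec: design}
\begin{proof}[Proof of Theorem~\ref{thm: main}, existence]
Keep the notation of Proposition~\ref{prop: frame}, and let $\beta_1,\dots,\beta_d$ be the half-basis, so that $d=(n-1)/2$. Since $P+\bar P=I-\one\one^*/n$, the diagonal entries of $nP$ equal $d$. That is,
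\begin{align}\label{eq: diagonal}
\sum_{f:\,f(x)\neq 0}w_f=d\qquad (x\in X).
\end{align}
Let $T$ be an $\F_3$-space, and put $X'=X\times T$, $n'=|X'|$, $d'=(n'-1)/2$. We take $T$ so large that $d'>\sum w_f$. The vectors $\beta_i\otimes\one$ and $\delta_x\otimes\chi_\tau$, for $x\in X$ and $\tau\in\hat T^+$, form an admissible half-basis $\mathcal H$ on $X'$. Let $\mathcal U$ be its complex span, and let $P_\beta$ be the projection onto $\C\beta$.

\emph{Step 1: a doubly stochastic matrix.} The coset $-2+m^2\Z[1/3]$ is dense in the reals, and $-2d'\equiv 1 \bmod m^2$. So this coset contains numbers $\theta_1,\dots,\theta_{d'}$ with sum $1$, so close to $1/d'$ that $0<\theta_j\sum w_f<1$. The numbers $(1-d\theta_j)/n$ are triadic, because $-2d\equiv 1\bmod m^2$. They are positive by \eqref{eq: diagonal}, and their sum is $|\hat T^+|$. Filling in a matrix greedily, we find triadic $\kappa_{j\tau}\geq 0$ with
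\begin{align*}
\sum_\tau\kappa_{j\tau}=\frac{1-d\theta_j}{n},\qquad \sum_j\kappa_{j\tau}=1.
\end{align*}
Put $\Theta_{\beta j}=\theta_j$ for $\beta=\beta_i\otimes\one$, and $\Theta_{\beta j}=\kappa_{j\tau}$ for $\beta=\delta_x\otimes\chi_\tau$. Then $\Theta$ is doubly stochastic. Define
\begin{align*}
C_j=n'\sum_{\beta\in\mathcal H}\Theta_{\beta j}P_\beta,\qquad \Lambda_j=\bigoplus_{\beta:\,\Theta_{\beta j}>0}R\beta .
\end{align*}

\emph{Step 2: random full vectors.} Fix $j$, and work on a uniform probability space whose size is a large power of $3$. Let $f$ be a random vector that equals each frame vector with probability $\theta_jw_f$, and equals $0$ otherwise. By \eqref{eq: diagonal}, the event $f(x)=0$ has probability $1-d\theta_j$. Divide it into events of probabilities $n\kappa_{j\tau}$, thereby defining a random $\tau(x)$. With further independent uniform phases $\zeta,\zeta_x\in\Omega$, put
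\begin{align*}
\phi_j=\zeta\, f\otimes\one+\sum_{x:\,f(x)=0}\zeta_x\,\delta_x\otimes\chi_{\tau(x)} .
\end{align*}
This is a full vector, and the mean of $\phi_j\phi_j^*$ is $C_j$. Its values span $\Lambda_j$, since the phases separate the summands and $1-\omega$ is a unit.

Let $G$ be an $\F_3$-space of size $g\geq m$. We consider arrays $(y_{jab})$, where $1\leq j\leq d'$ and $a,b\in G$, whose entries are vectors in $R^{X'}$. Let $\A$ be the distribution in which the entries are independent, and $y_{jab}$ is a copy of $\phi_j$.

\emph{Step 3: random orthogonal bases.} Let $u\in\{0,1\}^G$ have $m$ ones, and put $M=mI-2uu^T$. Then $MM^*=m^2I$, and $M$ has the coprime entries $m-2$ and $-2$. By admissibility, for each $\beta\in\mathcal H$ there is a unit multiple $N_\beta$ of $I$ or of $M$ such that
\begin{align*}
N_\beta N_\beta^*=\frac{g\,n'}{\|\beta\|^2}\,I.
\end{align*}
By Birkhoff's theorem, applied after clearing denominators, there is a random bijection $\sigma:\{1,\dots,d'\}\to\mathcal H$ with triadic probabilities and $\Pr(\sigma(j)=\beta)=\Theta_{\beta j}$. Choose $\Gamma_j,\Gamma_j'$ independently and uniformly from the $3$-group of $G\times G$ matrices generated by the translations and the diagonal matrices over $\Omega$. Let $\B$ be the distribution of the array
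\begin{align*}
y_{jab}=\big(\Gamma_jN_{\sigma(j)}\Gamma_j'\big)_{ab}\;\sigma(j).
\end{align*}
The random phases make distinct entries uncorrelated. The random translations give the scalar factor the mean square modulus $n'/\|\sigma(j)\|^2$. So $y_{jab}$ has second moment $C_j$, as it does under $\A$.

The $3$-group spans the full matrix ring over $R$, and the entries of $N_\beta$ generate the unit ideal. Hence the support of $\B$, like that of $\A$, spans $\bigoplus_{j,a,b}\Lambda_j$.

\emph{Step 4: the design.} View an array as a matrix whose column $(j,b)$ is $(y_{jab})_{a}\in\C^{X'\times G}$. For an array in $\supp\B$, the $gd'$ columns are orthogonal, and they have the same length.

Let $F$ be the function on $V=\F_3^{2k}$ provided by Theorem~\ref{thm: fourier}. Its columns $F_c$ are full vectors on $X'\times G\times V$. They lie in $\mathcal U\otimes\C^{G\times V}$, and so do their translates by $V$. The inner product of $F_c(\cdot+v)$ and $F_{c'}$ is
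\begin{align*}
|V|\sum_\xi\big\langle\hat F_c(\xi),\hat F_{c'}(\xi)\big\rangle\,\chi_\xi(v).
\end{align*}
The bracket vanishes for $c\neq c'$, and it does not depend on $\xi$ for $c=c'$. So the $gd'|V|$ translates are pairwise orthogonal, and they form a basis of $\mathcal U\otimes\C^{G\times V}$. Their conjugates form a basis of $\bar{\mathcal U}\otimes\C^{G\times V}$. Adjoin the vectors $\one\otimes\chi$, taking one $\chi$ from each conjugate pair of non-trivial characters of $G\times V$. We obtain a half-basis of full vectors on $n'g|V|$ points, and Lemma~\ref{lem: dictionary} applies.
\end{proof}

\section{Two operations over a finite valuation ring}\label{sec: ring}
Let $K$ be a field of characteristic $3$ with $Q$ elements, and let $S=K[\pi]/(\pi^Q)$. We identify $K$ with its dual by $\chi_a(v)=\omega^{\Tr(av)}$. Both lemmas below rest on the expansion
\begin{align}\label{eq: geometric}
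\frac{1}{1+a\pi}=\sum_{i=0}^{Q-1}(-a)^i\pi^i,
\end{align}
together with the fact that every function $K\to K$ is a polynomial of degree less than $Q$. In this section, $\mathcal A$ is a set of vectors that is stable under multiplication by $\Omega$.

The first operation sorts Fourier coefficients, by means of the characters of the unit group $U=1+\pi S$.

\begin{lem}\label{lem: sort}
Let $F_1,\dots,F_r:V\to\mathcal A$, and let $B$ be a set whose size is a power of $3$. For each $i$, let $(c_{ib})_{b\in B}$ list the non-zero coefficients of $F_i$, with multiplicity, padded with zeros. Then there are functions $F_i':W\to\mathcal A$ on an $\F_3$-space $W$, and a map $\theta:\hat W\to B$ whose fibers have a common size $9^\ell$, such that
\begin{align*}
\hat F_i'(\xi)\in 3^{-\ell}\,\Omega\, c_{i,\theta(\xi)}\qquad \textrm{for all } i \textrm{ and }\xi.
\end{align*}
\end{lem}
\begin{proof}
Add many new variables, and multiply the $F_i$ by distinct non-trivial characters in these variables. We may then assume that the domain is a field $K$, and that the $\hat F_i$ have disjoint supports, which miss $0$ and at least $|B|$ other elements. Identify $B$ with an additive subgroup of $K$. Choose a surjection $c:K\to B$ with $c(0)=0$ that sends the frequency of each non-zero $c_{ib}$ to $b$.

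The logarithmic derivative $u\mapsto u^{-1}\pi\,du/d\pi$ is a homomorphism from $U$ to $(\pi S,+)$. It takes $1+a\pi$ to $a\pi/(1+a\pi)$. By \eqref{eq: geometric}, some $K$-linear functional takes this to $c(a)$, for all $a\in K$. Composing with a projection $K\to B$, we get a surjective homomorphism $\theta:U\to B$ with
\begin{align*}
\theta(1+a\pi)=c(a)\qquad (a\in K).
\end{align*}
Its kernel $Y$ has order $3^\ell$ for some $\ell$. Give the set $Y$ any structure of an $\F_3$-space. Let $E$ be the character group of $(\pi S,+)$, and put $W=E\times Y$. Define
\begin{align*}
F_i'(x,y)=\sum_{a\in K}\hat F_i(a)\;x\big(y(1+a\pi)-1\big).
\end{align*}
The map $a\mapsto x(ya\pi)$ is a character of $K$, say $a\mapsto\chi_a(v)$. Hence $F_i'(x,y)=x(y-1)F_i(v)$ lies in $\mathcal A$.

The characters of $W$ are $(x,y)\mapsto x(u-1)\eta(y)$, where $u\in U$ and $\eta$ is a character of the space $Y$. The coefficient of $F_i'$ at $(u,\eta)$ is
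\begin{align*}
\frac{1}{|Y|}\sum_{a:\,c(a)=\theta(u)}\hat F_i(a)\;\bar\eta\Big(\frac{u}{1+a\pi}\Big).
\end{align*}
At most one term is non-zero, and the sum is $c_{i,\theta(u)}$ up to a factor in $\Omega$. Each $b\in B$ equals $\theta(u)$ for $|Y|^2$ pairs $(u,\eta)$.
\end{proof}

The second operation recombines coefficients, by means of the trace form. For $F:V\times\F_3\to\mathcal A$ and $a\in\hat V$, call the triple $(\hat F(a,j))_{j\in\F_3}$ the \emph{line} of $F$ at $a$. Given $e:\F_3\to\F_3$ and a triple $y=(y_j)$, let $D_ey=(\omega^{e(j)}y_j)$. Let $D_e'y$ be the triple of coefficients of the function $v\mapsto\omega^{e(v)}\sum_jy_j\omega^{jv}$.

\begin{lem}\label{lem: shear}
Let $F:V\times\F_3\to\mathcal A$ with $V\neq 0$, and let $c:\hat V\to\F_3$ be arbitrary. There is a function $F':V\times W\times\F_3\to\mathcal A$, where $|W|=9^\ell$, whose line at $(a,\xi)$ is $3^{-\ell}D_e$ applied to the line of $F$ at $a$. Here $e(j)=c(a)j^2+e_1j+e_0$, with $e_0,e_1$ depending on $(a,\xi)$. The same holds with $D'$ in place of $D$.
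\end{lem}
\begin{proof}
Identify $V$ with $K$, and put $W=S\times S$. Let $\lambda:S\to\F_3$ be the trace of the coefficient of $\pi^{Q-1}$, and let $\psi=\omega^\lambda$. The form $\lambda(xy)$ is non-degenerate. By \eqref{eq: geometric}, there is $\vartheta\in S$ with $\lambda\big(\vartheta/(1+a\pi)\big)=-c(a)$ for all $a\in K$. For $j\in\F_3$, put
\begin{align*}
\Psi_{a,j}(x,y)=\psi\big((1+a\pi)xy+j(x+\vartheta y)\big).
\end{align*}
Summing over $x$ first, we find that the coefficient of $\Psi_{a,j}$ at the character $\psi(\xi_1 x+\xi_2 y)$ is
\begin{align*}
\frac{1}{|S|}\,\psi\Big(-\frac{(j-\xi_1)(j\vartheta-\xi_2)}{1+a\pi}\Big)=\frac{\omega^{e(j)}}{|S|},
\end{align*}
with $e$ of the stated form. So the function
\begin{align*}
F'(u,x,y,v)=\sum_{a,j}\hat F(a,j)\,\chi_a(u)\,\omega^{jv}\,\Psi_{a,j}(x,y)
\end{align*}
has the lines required for $D$. For $D'$, use $\Psi_{a,v}$ in place of $\Psi_{a,j}$.

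It remains to check the values. Define $u'\in K$ by $\psi(a\pi xy)=\chi_a(u')$ for all $a$. The two functions equal $\psi(xy)F\big(u+u',v+\lambda(x+\vartheta y)\big)$ and $\psi\big(xy+v(x+\vartheta y)\big)F(u+u',v)$, respectively. Both lie in $\mathcal A$.
\end{proof}

\section{Proof of Theorem~\ref{thm: fourier}}\label{sec: proof}
Consider finite formal sums $\sum w_i[x_i]$, with $x_i\in\Q(\omega)^D$ and triadic $w_i\geq 0$, subject to $[\omega x]=[x]$ and $[0]=0$. The \emph{second moment} of such a sum is $\sum w_ix_ix_i^*$. Its \emph{span} is the $R$-span of the $x_i$ with $w_i>0$.

Put $\rho=\sqrt{-3}/3$, so that $\rho^2=-1/3$. A \emph{move} of sign $\epsilon=\pm 1$ is the replacement, within a formal sum,
\begin{align*}
w\big([y_0]+[y_1]+[y_2]\big)\;\longrightarrow\; w\sum_{k\in\F_3}\big[\epsilon\rho\,(y_0+\omega^ky_1+\omega^{2k}y_2)\big].
\end{align*}
A move of the opposite sign undoes it. So moves generate an equivalence relation $\sim$, which is compatible with addition and with triadic scaling.

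\begin{lem}\label{lem: monoid}
Formal sums $\A$ and $\B$ with the same span and the same second moment are equivalent.
\end{lem}
\begin{proof}
Let $M$ be the common span. We work with formal sums over $M$.

\emph{Step 1: equivalence after adding a catalyst.} Let $\mathcal G$ be the group completion of the monoid of equivalence classes. It is a $\Z[1/3]$-module. Write $q(x)\in\mathcal G$ for the class of $[x]$, and put $p(x,y)=q(x+y)-q(x)-q(y)$.

Moves with $y_1=y_2=0$ give $q(x)=3q(\pm\rho x)$. Hence $q$ is even, and
\begin{align*}
\sum_k q(x+a_k)=3\big(q(x)+q(y_1)+q(y_2)\big),\qquad a_k=\omega^ky_1+\omega^{2k}y_2.
\end{align*}
Subtracting the case $x=0$, we get $\sum_k p(x,a_k)=0$. Every triple in $M$ with sum zero has the form $(a_k)$. It follows that $p$ is biadditive, hence $\Z[1/3]$-bilinear.

As $p(\omega x,\omega y)=p(x,y)$, we have $p(ax,by)=p(a\bar bx,y)$ for $a,b\in R$. Also, $p(x,\omega x)=q(-\omega^2x)-2q(x)=-q(x)$, and so $q(ax)=|a|^2q(x)$. Since $R$ is a principal ideal domain, $M$ has a basis $(e_k)$, and
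\begin{align*}
q\Big(\sum a_ke_k\Big)=\sum_k|a_k|^2q(e_k)+\sum_{k<l}p(a_k\bar a_le_k,e_l).
\end{align*}
Thus $q(x)$ is a $\Z[1/3]$-linear function of $xx^*$. Therefore $\A$ and $\B$ agree in $\mathcal G$. This means that $\A+\D\sim\B+\D$ for some formal sum $\D$ over $M$.

\emph{Step 2: removing the catalyst.} Call $x$ \emph{available} if $\A\sim w[x]+\A'$ for some $w>0$ and some $\A'$. Finitely many available vectors are available simultaneously, since $\A$ can be divided into $3^t$ equal parts. The available vectors are closed under multiplication by $\omega$ and $\rho^{\pm1}$, and under $(x,y)\mapsto\rho(x+y)$. As $-1=\omega+\omega^2$, they form an $R$-module, which must be $M$. The same applies to $\B$. So, if $w$ is a small power of $3$, then both $\frac13\A$ and $\frac13\B$ are equivalent to sums that contain $w\D$.

Using $w\A+w\D\sim w\B+w\D$ repeatedly, we get $\frac13\A+w\D\sim\frac13\B+w\D$. Thus a part $\frac13\A$ can be converted into $\frac13\B$ in the presence of another part equal to $\frac13\A$ or $\frac13\B$. Converting the three thirds of $\A$ in turn, we obtain $\A\sim\B$.
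\end{proof}

Now let $\A,\B$ be as in Theorem~\ref{thm: fourier}, and put $\mathcal A=\Omega\cdot\supp\A$. Say that $F:V\to\mathcal A$ \emph{realizes} a formal sum $\D$ at scale $k$ if
\begin{align*}
\sum_{\xi}\big[3^k\hat F(\xi)\big]=9^k\,\D .
\end{align*}
Multiplying $F$ by $\omega^{vv'}$, in two new variables, raises the scale by one.

\begin{lem}\label{lem: move}
If a formal sum is realized, then so is the result of any move.
\end{lem}
\begin{proof}
Let the move have data $w,y_0,y_1,y_2,\epsilon$, and let $F$ realize the sum at a scale $k$ for which $9^kw$ is an integer. Arrange the non-zero coefficients of $F$, padded with zeros, in a table with three columns and a power of $3$ rows. Do this so that $9^kw$ \emph{active} rows read $3^{-k}(y_0,y_1,y_2)$, up to factors in $\Omega$.

Apply Lemma~\ref{lem: sort} to three copies of $F$, with $B$ the set of cells of the table. For the copy indexed by $j\in\F_3$, use the table with its columns shifted cyclically by $j$. We obtain functions $F_j'$ on $W$. The function
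\begin{align*}
F''(x,v',v)=\omega^{vv'}F'_{v'}(x)
\end{align*}
has coefficient $\frac13\omega^{-\eta j}\hat F_j'(\xi)$ at $(\xi,\eta,j)$. So each line of $F''$ is $3^{-\ell-1}$ times a row of the table, up to a cyclic shift and to factors in $\Omega$. Each row accounts for $9^{\ell+1}$ lines.

Every function $\F_3\to\F_3$ is a polynomial of degree at most $2$. By Lemma~\ref{lem: shear} for $D$, we can therefore bring each active line to the form $x_j=\omega^{\epsilon j^2+e_1j+e_0}\,y_{i+j}$, up to the common scale. Next, apply Lemma~\ref{lem: shear} for $D'$, with $c=\epsilon$ on the active lines and $c=0$ on the others. The affine part of $e$ only shifts a line cyclically and multiplies it by an element of $\Omega$. Since $\frac13\sum_v\omega^{\epsilon v^2}=\epsilon\rho$, multiplication by $\omega^{\epsilon v^2}$ turns $(x_j)$ into the triple
\begin{align*}
\Big(\epsilon\rho\,\omega^{-\epsilon l^2}\sum_j\omega^{-\epsilon j^2+2\epsilon jl}\,x_j\Big)_{l\in\F_3}.
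\end{align*}
Up to order and factors in $\Omega$, these are the three outputs of the move. The other lines are unchanged, up to order and factors in $\Omega$. At each stage, all lines are scaled by a common factor $3^{-\ell'}$ and repeated $9^{\ell'}$ times. So the final function realizes the result of the move.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: fourier}]
As the probabilities are triadic, there is a function $F_0$ on an $\F_3$-space whose values have distribution $\A$. It realizes $\D=\sum_\xi[\hat F_0(\xi)]$ at scale $0$. By Parseval's identity and Fourier inversion, $\D$ has the same second moment and span as $\A$, hence as $\B$. Lemmas~\ref{lem: monoid} and \ref{lem: move} show that some $F$ realizes $\B$, at some scale $k$.

Since $\B$ has total weight $1$ and $0\notin\supp\B$, the function $F$ has exactly $9^k$ non-zero coefficients, all in $3^{-k}\,\Omega\cdot\supp\B$. Apply Lemma~\ref{lem: sort} to $F$, with $|B|=9^k$ and no padding. We get an $\mathcal A$-valued function on a space of size $9^{k+\ell}$, all of whose coefficients lie in $3^{-k-\ell}\,\Omega\cdot\supp\B$.
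\end{proof}

\end{document}
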